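\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremi}{Theorem}
\renewcommand{\thetheoremi}{\Alph{theoremi}}
\newtheorem{corollaryi}[theoremi]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Lw}{\mathcal L_{\omega_1\omega}}
\newcommand{\EFD}{\mathrm{EFD}}
\newcommand{\qr}{\operatorname{qr}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\bB}{\mathbf B}
\newcommand{\bM}{\mathbf M}
\renewcommand{\phi}{\varphi}

\title{Games on Boolean algebras and Vaught's conjecture}
\author{Claude}
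\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the class of countable Boolean algebras is faithfully Borel complete. Every $\Lw$-sentence has a counterpart whose models are Boolean algebras, and the countably infinite models of the two sentences correspond bijectively, up to isomorphism, through Borel maps. Vaught's conjecture for $\Lw$ is therefore equivalent to its special case for Boolean algebras. The correspondence $M\mapsto\bB(M)$ is established by a transfer of strategies between Ehrenfeucht--Fra\"iss\'e games, which shows that $M\equiv_{\omega\cdot\alpha}N$ implies $\bB(M)\equiv_\alpha\bB(N)$. The algebras are assembled using a strengthening of Ketonen's theorem that controls the complements of direct factors.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the classes of countable Boolean algebras that can be axiomatized in the infinitary logic $\Lw$.

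Friedman and Stanley \cite{FS} proposed to compare classes of countable structures by Borel maps that preserve and reflect isomorphism. A class is \emph{Borel complete} if every other class can be mapped into it in this way. Such a map need not carry axiomatizable classes to axiomatizable classes, because the closure of its image under isomorphism is in general only analytic. When it does, the map is called \emph{faithful}, and this gives the stronger notion of a \emph{faithfully Borel complete} class (see \S\ref{ss.borel}). The distinction matters for Vaught's conjecture, whose infinitary form says that an $\Lw$-sentence has either countably many or perfectly many countable models up to isomorphism. A faithful reduction carries counterexamples to counterexamples.

The two notions are known to differ. Graphs are faithfully Borel complete (see \cite{Gao2}), and so are torsion-free abelian groups, by work of Paolini and Shelah \cite{PS}. Linear orders and trees are Borel complete \cite{FS}, but Steel \cite{Steel} proved Vaught's conjecture for them, and Gao \cite{Gao1} showed that linear orders and simple trees are not faithfully Borel complete.

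Boolean algebras appear to belong with the second group. Each countable one is the interval algebra of a linear order, and Iverson \cite{Iverson} proved Vaught's conjecture for their first order theories. Camerlo and Gao \cite{CG} proved that they are Borel complete. To our knowledge it has remained open since then whether they are faithfully Borel complete (see \cite{CG,Gao1} and \cite[Chapter 13]{Gao2} for the background to this problem). We show that they are.

\begin{theoremi}[Theorem~\ref{thm:main}]\label{A}
Let $\mathcal L$ be a countable relational language. There are an $\Lw$-sentence $\sigma$, whose models are Boolean algebras, and Borel maps $M\mapsto\bB(M)$ and $B\mapsto\bM(B)$ that induce mutually inverse bijections between the isomorphism types of countably infinite $\mathcal L$-structures and those of countable models of $\sigma$. In particular, countable Boolean algebras are faithfully Borel complete.
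\end{theoremi}

Combined with Gao's theorem, this shows that Boolean algebras have no faithful reduction to linear orders. It also shows that an analogue of Steel's theorem for Boolean algebras would prove the whole of Vaught's conjecture. We do not decide the conjecture itself.

\begin{corollaryi}[Corollary~\ref{cor:vaught}]\label{B}
Vaught's conjecture holds for all $\Lw$-sentences if and only if it holds for those whose models are Boolean algebras.
\end{corollaryi}

Our method is taken from the work of De Bondt, Vaccaro, Veli\v ckovi\'c and Vignati on AF-algebras \cite{DVVV}, whose result was extended to classifiable $\mathrm C^*$-algebras in \cite{PST}. They turn a winning strategy in a game between two $K_0$-groups into a winning strategy in a game between the algebras. One move in an algebra is simulated by a finite block of moves in the invariant, and the answer is lifted by the existence and uniqueness theorems of Elliott's classification. Countable Boolean algebras are the algebras of projections of commutative unital AF-algebras, but there $K_0$ is no simpler than the algebra. We construct instead a class of Boolean algebras with a different invariant $\bM(B)$, which can be any countably infinite structure and which obeys existence and uniqueness theorems of the same kind. Write $\equiv_\alpha$ for agreement on sentences of quantifier rank at most $\alpha$.

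\begin{theoremi}[Theorem~\ref{thm:transfer} and Proposition~\ref{prop:translate}]\label{C}
There is $\gamma<\omega_1$ such that, for all countable models $B,B'$ of $\sigma$ and all $\alpha<\omega_1$,
\[
\bM(B)\equiv_{\omega\cdot\alpha}\bM(B')\ \Rightarrow\ B\equiv_\alpha B',
\qquad
B\equiv_{\gamma+\alpha}B'\ \Rightarrow\ \bM(B)\equiv_\alpha\bM(B').
\]
\end{theoremi}

The invariant is stored in the failure of cancellation for direct products. We assign an algebra to each embedding between finite structures, so that composition of embeddings becomes direct product. The algebra $\bB(M)$ is the weak product of the algebras assigned to a chain of finite substructures exhausting $M$. Ketonen \cite{Ketonen} proved that every countable commutative semigroup embeds into the isomorphism types of countable Boolean algebras under direct product, so such an assignment exists. To read $M$ back we must also know that no unintended complements occur. This is part (iii) of the next result, whose first two parts are Ketonen's theorem.

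\begin{theoremi}[Theorem~\ref{thm:blocks}]\label{D}
For every countable conical commutative monoid $S$ there are countable Boolean algebras $B_s$, for $s\in S$, such that
\begin{enumerate}[label=(\roman*)]
\item $B_{s+t}\cong B_s\times B_t$;
\item $B_s\cong B_t$ only if $s=t$;
\item if $s\ne t$ and $B_t\cong B_s\times C$, then $C\cong B_u$ for some $u\in S$.
\end{enumerate}
\end{theoremi}

The proof does not use Ketonen's theorem. It combines Dobbertin's measures \cite{Dobbertin} with Wehrung's way of adjoining refinements to a monoid \cite{Wehrung}. The devices of counting marked points, and of marking closed sets by Cantor--Bendixson ranks, come from Ketonen's work (see also \cite{Pierce}). What we add is a generic choice of the counts, under which the elements of $S$ stay recognizable.

Theorem~\ref{C} also applies to Scott ranks. Gonzalez and Harrison-Trainor \cite{GH} proved that a satisfiable sentence about linear orders always has a model whose Scott sentence is only slightly more complex than the sentence itself. For Boolean algebras there is no such bound.

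\begin{corollaryi}[Corollary~\ref{cor:gaps}]\label{E}
There is $\delta<\omega_1$ with the following property. For every $\beta<\omega_1$ there is a satisfiable sentence of rank at most $\delta$ whose countable models are Boolean algebras, none of which has a Scott sentence of rank at most $\beta$.
\end{corollaryi}

We have not tried to estimate the ordinals in these statements.

\begin{question}
How small can $\gamma$ and $\delta$ be? Can they be taken below $\omega\cdot2$?
\end{question}

The monoid we use is far from cancellative, and it is natural to ask whether this is necessary.

\begin{question}
Call a Boolean algebra \emph{separative} if $A\times A\cong A\times C\cong C\times C$ implies $A\cong C$ for all its direct factors $A$ and $C$. Does Vaught's conjecture hold for sentences whose countable models are separative Boolean algebras?
\end{question}

After the preliminaries in \S\ref{s.prelim}, we prove Theorem~\ref{D} in \S\ref{s.blocks}. Only its statement is used afterwards. In \S\ref{s.forward} we define the invariant and carry out the transfer of strategies. The converse implication, Theorem~\ref{A} and the corollaries are proved in \S\ref{s.back}.

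\section{Preliminaries}\label{s.prelim}

We identify $n\in\N$ with $\{0,\dots,n-1\}$. The one-element Boolean algebra is allowed. For $a\in B$ we write $B|a$ for the Boolean algebra of elements below $a$, so that $B|b\cong B|a\times B|(b-a)$ when $a\le b$. A \emph{Stone space} is a compact metrizable zero-dimensional space, possibly empty. Stone duality matches these spaces with countable Boolean algebras, and disjoint unions with products.

\subsection{Games and Infinitary Logic}

The quantifier rank $\qr(\phi)$ of an $\Lw$-formula is $0$ for atomic formulas. It is unchanged by negation, passes to the supremum under countable conjunctions and disjunctions, and increases by one with each quantifier.

The dynamic Ehrenfeucht--Fra\"iss\'e game $\EFD_\alpha(M,N)$ has a clock, initially set to $\alpha$. As long as the clock is positive, Player I lowers it to a smaller ordinal and picks an element of one structure, and Player II picks an element of the other. Player II wins if the pairs of elements played induce an isomorphism between the substructures they generate. If Player II follows a winning strategy, then the pairs played so far always form a partial isomorphism, since Player I may end the match at the next move.

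\begin{theorem}[Karp, Scott; see {\cite[Chapter 7]{Vaananen}}]\label{thm:KS}
Let $M$ and $N$ be countable structures in a countable language, and let $\alpha<\omega_1$.
\begin{enumerate}[label=(\roman*)]
\item $M\equiv_\alpha N$ if and only if Player II has a winning strategy in $\EFD_\alpha(M,N)$.
\item There is a sentence of rank at most $\alpha$ whose countable models are exactly the structures that are $\equiv_\alpha$ to $M$.
\item $M$ has a \emph{Scott sentence}, that is, a sentence whose countable models are exactly the structures isomorphic to $M$. Hence $M\cong N$ if $M\equiv_\beta N$ for all $\beta<\omega_1$.
\end{enumerate}
\end{theorem}

\subsection{Faithful Reductions}\label{ss.borel}

Let $\Mod(\phi)$ be the standard Borel space of models of $\phi$ with universe $\N$. By the L\'opez-Escobar theorem, the sets $\Mod(\phi)$ are exactly the isomorphism-invariant Borel sets of structures (see \cite{Gao2}). A \emph{Borel reduction} is a Borel map $f\colon\Mod(\phi)\to\Mod(\psi)$ such that $M\cong N$ if and only if $f(M)\cong f(N)$. It is \emph{faithful} if, for every invariant Borel set $Z\subseteq\Mod(\phi)$, the closure of $f(Z)$ under isomorphism is Borel. The class $\Mod(\psi)$ is \emph{faithfully Borel complete} if every $\Mod(\phi)$ has a faithful Borel reduction to it.

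\emph{Vaught's conjecture} for $\phi$ says that $\Mod(\phi)$ either has countably many isomorphism types or contains a perfect set of pairwise non-isomorphic structures. Functions and constants can be replaced by their graphs, so we lose nothing by taking the language of $\phi$ to be relational, with symbols of positive arity.

\subsection{Refinement Monoids and Measures}

All monoids are commutative. A monoid is \emph{conical} if $x+y=0$ implies $x=y=0$. A submonoid $S\subseteq T$ is \emph{unitary} if $s\in S$, $t\in T$ and $s+t\in S$ imply $t\in S$. A \emph{refinement} of an equation $a_0+a_1=b_0+b_1$ is a matrix $(c_{ij})_{i,j<2}$ with row sums $a_i$ and column sums $b_j$. A \emph{refinement monoid} is a monoid in which every such equation has a refinement. By induction, equations with more summands then have refinements too.

Let $X$ be a Stone space. A \emph{V-measure} on $X$ with values in $T$ is a finitely additive map $\mu$ from the clopen subsets of $X$ to $T$ which vanishes only on $\emptyset$ and has the following property: if $\mu(a)=t_0+t_1$, then $a$ splits into two clopen sets of measures $t_0$ and $t_1$.

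\begin{theorem}[Dobbertin \cite{Dobbertin}]\label{thm:dob}
Let $T$ be a countable conical refinement monoid and let $t\in T$. There is a Stone space $X_t$ with a V-measure $\mu$ such that $\mu(X_t)=t$. It is unique up to measure-preserving homeomorphism.
\end{theorem}

In particular, a clopen subset of $X_t$ of measure $u$ is a copy of $X_u$.

\section{From Monoids to Boolean Algebras}\label{s.blocks}

This section proves Theorem~\ref{D}, in the following form.

\begin{theorem}\label{thm:blocks}
Let $S$ be a countable conical monoid. There are countable Boolean algebras $B_s$, for $s\in S$, with $B_0$ trivial and all the others infinite, such that
\begin{enumerate}[label=(\roman*)]
\item $B_{s+t}\cong B_s\times B_t$;
\item $B_s\cong B_t$ only if $s=t$;
\item if $s\ne t$ and $B_t\cong B_s\times C$, then $C\cong B_u$ for some $u\in S$.
\end{enumerate}
\end{theorem}

Note that in (iii) we necessarily have $t=s+u$, by (i) and (ii).

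We first enlarge $S$ to a refinement monoid in which the elements of $S$ can be recognized by counting. We then build the counts into the topology of the spaces of Theorem~\ref{thm:dob}.

\subsection{Adding Refinements}

Let $R$ be the monoid consisting of the zero sequence, all sequences in $\N^\N$ that tend to infinity, and an absorbing element $\infty$. Elements other than $\infty$ are called \emph{finite}. A \emph{weight} on a monoid $H$ is a homomorphism $\nu\colon H\to R$ that vanishes only at $0$. A monoid that has a weight is conical.

The extension in the next lemma is the one used in \cite{Wehrung}. The point is the statement about weights.

\begin{lemma}\label{lem:step}
Let $a_0+a_1=b_0+b_1$ be an equation between non-zero elements of a countable monoid $H$. Then $H$ is a unitary submonoid of a countable monoid $H'$ in which the equation has a refinement. Moreover, every weight $\nu$ on $H$ extends to a weight on $H'$ in such a way that $y\in H'$ and $\nu(y)\in\nu(H)\setminus\{\infty\}$ imply $y\in H$.
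\end{lemma}

\begin{proof}
Let $H'$ be obtained by adjoining to $H$ four generators $c_{ij}$, subject to the relations
\begin{equation}\label{eq:rel}
c_{i0}+c_{i1}=a_i,\qquad c_{0j}+c_{1j}=b_j\qquad(i,j<2).
\end{equation}
Define the degree of a formal sum $x+\sum n_{ij}c_{ij}$, where $x\in H$, to be $n_{00}+n_{11}-n_{01}-n_{10}$. The relations preserve degrees, so we get a homomorphism $\deg\colon H'\to\mathbb Z$.

If a formal sum has degree zero, we can pair off its diagonal generators with its off-diagonal ones. Thus $n_{ij}=l_i+m_j$ for some $l_0,l_1,m_0,m_1\in\N$, and the sum is equal in $H'$ to
\begin{equation}\label{eq:red}
x+l_0a_0+l_1a_1+m_0b_0+m_1b_1 .
\end{equation}
Two choices of these coefficients differ by adding the same integer to both $l_i$ and subtracting it from both $m_j$. Since $a_0+a_1=b_0+b_1$, the element \eqref{eq:red} of $H$ does not depend on the choice. It is also unchanged when one of the relations \eqref{eq:rel} is applied to the formal sum. Hence $H$ embeds in $H'$, with image $\deg^{-1}(0)$. In particular $H$ is unitary in $H'$.

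Now let $\nu$ be a weight on $H$. If both $a_i$, or both $b_j$, have finite weight, then all four elements do. After relabelling, which at most changes the sign of $\deg$, the set of terms of finite weight is therefore one of
\[
\emptyset,\quad\{a_0\},\quad\{b_0\},\quad\{a_0,b_0\},\quad\{a_0,a_1,b_0,b_1\}.
\]
Put $\nu(c_{ij})=\infty$ if $\nu(a_i)=\nu(b_j)=\infty$. Otherwise let $\nu(c_{ij})$ be the corresponding entry of
\[
\begin{pmatrix}\xi&\nu(a_0)-\xi\\ \nu(b_0)-\xi&\nu(a_1)-\nu(b_0)+\xi\end{pmatrix},
\]
for a sequence $\xi$ that we choose below. In each of the five cases the entries that are used involve only finite weights, and the relations \eqref{eq:rel} are respected. In the first case no $\xi$ is needed, and every element of finite weight lies in $H$.

In the other cases, the entries used are non-negative at the coordinate $k$ exactly when $\xi(k)$ lies in a certain interval with integer endpoints. The length of this interval is the least $k$-th coordinate of the finite weights among $\nu(a_0),\nu(a_1),\nu(b_0),\nu(b_1)$, so it tends to infinity with $k$. Choose each $\xi(k)$ to be an integer in the interval, at distance at most $1$ from its midpoint. Then all the entries used tend to infinity, and $\nu$ extends to a weight on $H'$.

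There are continuum many such $\xi$. We may therefore take $\xi$ outside the countable $\mathbb Q$-vector space $V$ spanned by $\nu(H)\setminus\{\infty\}$. If $y\in H'$ has finite weight, then $\nu(y)\in V+\deg(y)\xi$. So $\nu(y)\in V$ forces $\deg(y)=0$, that is, $y\in H$.
\end{proof}

\begin{proposition}\label{prop:T}
Every countable conical monoid $S$ is a unitary submonoid of a countable refinement monoid $T$ that has two weights $\nu^0,\nu^1$ with the following properties. For every non-zero $s\in S$,
\begin{enumerate}[label=(\roman*)]
\item $\nu^0(s)=\nu^1(s)=\infty$;
\item $s=p^0_s+p^1_s$, where for each $\varepsilon<2$ the element $p_s^\varepsilon$ is the only $y\in T$ with $\nu^\varepsilon(y)=\nu^\varepsilon(p_s^\varepsilon)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Obtain $H_0$ from $S$ by adjoining generators $p^0_s,p^1_s$ and relations $p^0_s+p^1_s=s$, for all $s\neq0$. Every element of $H_0$ has a unique expression $x+\sum_s(n_sp^0_s+m_sp^1_s)$ with $x\in S$ and $\min(n_s,m_s)=0$ for all $s$. The map sending this element to $(n_s-m_s)_s$ is a homomorphism into a group, and $S$ is the preimage of $0$. So $S$ is unitary in $H_0$.

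Choose $\mathbb Q$-linearly independent finite elements $f_s\in R$, for instance distinct positive powers of the identity sequence. For $s\ne0$ put
\[
\nu^\varepsilon(p_s^\varepsilon)=f_s,\qquad\nu^\varepsilon(p_s^{1-\varepsilon})=\nu^\varepsilon(s)=\infty .
\]
Since $S$ is conical, this defines two weights on $H_0$. The elements of finite $\nu^\varepsilon$-weight are the sums of generators $p^\varepsilon_s$. By linear independence, (ii) holds in $H_0$.

Now apply Lemma~\ref{lem:step} repeatedly, extending both weights each time, to get a chain $H_0\subseteq H_1\subseteq\cdots$. Arrange the steps so that every equation between non-zero elements is eventually refined. An equation with a zero term always has a refinement, so $T=\bigcup_nH_n$ is a refinement monoid. Each $H_n$ is unitary in $H_{n+1}$, so $S$ is unitary in $T$. If $y\in H_{n+1}$ and $\nu^\varepsilon(y)=f_s$, then $y\in H_n$ by the lemma. Descending to $H_0$, we get $y=p_s^\varepsilon$.
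\end{proof}

\subsection{Removing Marks}

A \emph{marked space} is a Stone space $X$ with a sequence $(F_k)_{k\ge1}$ of closed subsets, infinitely many of which are equal to $X$. An isomorphism of marked spaces is a homeomorphism that preserves each $F_k$. A clopen subset $a\subseteq X$ is marked by the sets $F_k\cap a$. We now turn a marked space $X$ into an unmarked Stone space $Y(X)$.

For $k\ge1$, let $Z_k$ be obtained by identifying the last point of the ordinal space $\omega^k+1$ with a point of the Cantor set. Call the identified point $z_k$. For each $k$ with $F_k\ne\emptyset$, choose points $x_{k,i}\in F_k$, for $i\in\N$, so that every non-empty relatively open subset of $F_k$ contains $x_{k,i}$ for infinitely many $i$. Take a copy $Z_{k,i}$ of $Z_k$ for each such pair $(k,i)$, and put
\[
Y(X)=X\sqcup\bigsqcup_{k,i}Z_{k,i}.
\]
Let $\rho\colon Y(X)\to X$ be the identity on $X$ and send $Z_{k,i}$ to $x_{k,i}$. Give $Y(X)$ the topology whose basis is the Boolean algebra generated by the clopen subsets of the $Z_{k,i}$ and the sets $\rho^{-1}(a)$, for $a\subseteq X$ clopen. Every member $U$ of this algebra agrees with $\rho^{-1}(U\cap X)$ outside finitely many of the $Z_{k,i}$. It follows that $Y(X)$ is compact. The algebra is countable and separates points, so $Y(X)$ is a Stone space and the algebra consists of all its clopen sets.

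\begin{lemma}\label{lem:marks}
Let $X$ and $X'$ be marked spaces.
\begin{enumerate}[label=(\roman*)]
\item The homeomorphism type of $Y(X)$ depends only on the isomorphism type of $X$. Moreover $\rho^{-1}(a)\cong Y(a)$ for every clopen $a\subseteq X$.
\item Every homeomorphism of $Y(X')$ onto a clopen set $U\subseteq Y(X)$ restricts to an isomorphism of marked spaces $X'\to U\cap X$.
\item If $U\subseteq Y(X)$ is clopen and $U\cap X$ meets every $F_k$, then $U\cong Y(U\cap X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $(x_{k,i})$ and $(x'_{k,i})$ be two admissible choices of points, and fix a metric $d$ on $X$. For each $k$ with $F_k\neq\emptyset$, going back and forth produces a permutation $\pi_k$ of $\N$ such that
\[
d(x_{k,i},x'_{k,\pi_k(i)})<2^{-k-\min(i,\pi_k(i))}\qquad(i\in\N).
\]
For a given clopen $a\subseteq X$ there are then only finitely many pairs $(k,i)$ for which $a$ separates $x_{k,i}$ from $x'_{k,\pi_k(i)}$. So the bijection that fixes $X$ and carries $Z_{k,i}$ to $Z_{k,\pi_k(i)}$ is a homeomorphism. For the second assertion, the points $x_{k,i}$ that lie in $a$ are an admissible choice for $a$.

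(ii) Call a point \emph{scattered} if it has a countable neighborhood. For a non-scattered point $y$, let $r(y)$ be the least ordinal $\beta$ such that, in some neighborhood of $y$, all scattered points have Cantor--Bendixson rank less than $\beta$. These notions are local.

In $Z_k$ we have $r(z_k)=k$, and $r=0$ at the other non-scattered points. A neighborhood in $Y(X)$ of a point of $X$ contains copies of $Z_k$ for infinitely many $k$. So the points of $X$ are non-scattered and have $r=\omega$. Such a point is a limit of copies of $z_k$ exactly when it lies in $F_k$. Therefore
\[
X=\{y:r(y)=\omega\},\qquad F_k=X\cap\overline{\{y:r(y)=k\}}.
\]
Evaluated inside $U$, the same expressions define $U\cap X$ and $U\cap F_k$. This proves (ii).

(iii) Put $a=U\cap X$. Removing finitely many $Z_{k,i}$ from $\rho^{-1}(a)$ leaves a copy of $Y(a)$, by (i). So $U$ is a disjoint union of a copy of $Y(a)$ and finitely many clopen subsets of spaces $Z_k$. It suffices to show that $Y(a)\sqcup W\cong Y(a)$ for every clopen $W\subseteq Z_k$.

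Since $a$ meets $F_k$, there are distinct indices $i_0,i_1,\dots$ such that the points $x_{k,i_n}$ lie in $a$ and converge. Send $W$ to its copy in $Z_{k,i_0}$, send its copy in $Z_{k,i_n}$ to its copy in $Z_{k,i_{n+1}}$, and fix everything else. A clopen subset of $a$ contains either almost all or almost none of the $x_{k,i_n}$, so this bijection is a homeomorphism.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:blocks}]
Take $T,\nu^0,\nu^1$ as in Proposition~\ref{prop:T}, and the spaces $(X_t,\mu)$ of Theorem~\ref{thm:dob}. Let $\Lambda$ be the countable family of homomorphisms $T\to\N\cup\{\infty\}$ given by the coordinates of $\nu^0$ and $\nu^1$. Here every coordinate of $\infty$ is $\infty$. For $\lambda\in\Lambda$ and $x\in X_t$ put
\[
m_\lambda(x)=\min\{\lambda(\mu(a)):a\text{ is a clopen neighborhood of }x\}.
\]
We claim that for every clopen $a\subseteq X_t$,
\begin{equation}\label{eq:count}
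\lambda(\mu(a))=\sum_{x\in a}m_\lambda(x).
\end{equation}
If $m_\lambda$ takes the value $\infty$ on $a$, both sides are infinite. Otherwise each $x\in a$ has a clopen neighborhood $a_x\subseteq a$ at which the minimum is attained. On a clopen subset of $a_x$, the function $\lambda\circ\mu$ has the value $m_\lambda(x)$ or $0$, according to whether the subset contains $x$ or not. So \eqref{eq:count} holds for such subsets, and $a$ is a finite disjoint union of them. This proves the claim. It also shows that $\lambda(\mu(a))=\infty$ only if $m_\lambda$ takes the value $\infty$ on $a$.

Mark $X_t$ by the closed sets $\{x:m_\lambda(x)\ge j\}$, for $(\lambda,j)\in\Lambda\times\N$, listed in an order that does not depend on $t$. The sets with $j=0$ are equal to $X_t$. The marks are defined locally from $\mu$, so a clopen subset of $X_t$ of measure $u$ is isomorphic to $X_u$ as a marked space. For $s\in S$, let $B_s$ be the algebra of clopen subsets of $Y(X_s)$. It is trivial for $s=0$ and infinite otherwise.

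Since $X_{s+t}$ splits into copies of $X_s$ and $X_t$, assertion (i) follows from Lemma~\ref{lem:marks}(i).

For (ii) and (iii) we may assume that $s\ne0$. Let $g$ be a homeomorphism of $Y(X_s)$ onto a clopen set $U\subseteq Y(X_t)$. By Lemma~\ref{lem:marks}(ii), $g$ maps $X_s$ onto $a=U\cap X_t$ and preserves the marks. By \eqref{eq:count} it preserves $\nu^0\circ\mu$ and $\nu^1\circ\mu$. Split $X_s$ into clopen sets $P^0,P^1$ with $\mu(P^\varepsilon)=p^\varepsilon_s$. Then $\nu^\varepsilon(\mu(gP^\varepsilon))=\nu^\varepsilon(p_s^\varepsilon)$, so $\mu(gP^\varepsilon)=p^\varepsilon_s$ by Proposition~\ref{prop:T}(ii). Hence
\[
\mu(a)=p^0_s+p^1_s=s .
\]
If $U=Y(X_t)$, this says that $s=t$, which proves (ii).

In general put $u=\mu(X_t\setminus a)$. Then $s+u=t$, so $u\in S$ because $S$ is unitary in $T$. If $s\ne t$, then $u\ne0$, and therefore $\lambda(u)=\infty$ for all $\lambda\in\Lambda$. Thus $X_t\setminus a$ meets every mark. By Lemma~\ref{lem:marks}(iii), the complement of $U$ is homeomorphic to $Y(X_t\setminus a)\cong Y(X_u)$. This proves (iii).
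\end{proof}

\section{From Structures to Boolean Algebras}\label{s.forward}

Fix a countable relational language $\mathcal L$ and an enumeration of its symbols. Let $\mathcal L_n$ consist of the first $n$ symbols, or of all of them if there are fewer. In \S\ref{ss.inv} we define the sentence $\sigma$ and the maps $\bB$ and $\bM$. In \S\ref{ss.transfer} we prove the first half of Theorem~\ref{C}.

\subsection{The Invariant}\label{ss.inv}

A \emph{shape} of level $n$ is an $\mathcal L_n$-structure $x$ with universe $n$, and we write $|x|=n$. The only shape of level $0$ is $\emptyset$. For shapes with $|x|<|y|$, an \emph{arrow} $h\colon x\to y$ is an embedding of $x$ into the $\mathcal L_{|x|}$-reduct of $y$. The shapes $x$ and $y$ are part of the data of $h$. The \emph{span} of $h$ is the set $\{k:|x|\le k<|y|\}$.

A finite family of arrows is \emph{consistent} if their spans are pairwise disjoint and any two arrows with adjacent spans are composable. Its \emph{reduction} is obtained by composing each maximal run of arrows with adjacent spans. Let $S$ consist of the reductions of consistent families, together with an absorbing element $\infty$. The sum of two reduced families is the reduction of their disjoint union if that union is consistent, and is $\infty$ otherwise.

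Replacing a consistent subfamily by its reduction affects neither the consistency nor the reduction of a family. So addition is associative, and $S$ is a countable conical monoid whose zero is the empty family. If $s+u=t\ne\infty$, then the union of the spans in $t$ is the disjoint union of those in $s$ and those in $u$.

Write $[h]$ for the family with the single member $h$. For a shape $x\neq\emptyset$, write $[x]$ for $[h]$, where $h$ is the unique arrow $\emptyset\to x$, and put $[\emptyset]=0$. For arrows $h\colon x\to y$ and $g\colon y\to z$ we have
\[
[x]+[h]=[y],\qquad[h]+[g]=[g\circ h].
\]
Conversely, by looking at spans we see that
\begin{equation}\label{eq:div}
|x|<|y|\text{ and }[x]+u=[y]\quad\Rightarrow\quad u=[h]\text{ for an arrow }h\colon x\to y .
\end{equation}
For the rest of the paper, $(B_s)_{s\in S}$ is the family given by Theorem~\ref{thm:blocks} for this monoid.

\begin{definition}
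An element $a$ of a countable Boolean algebra $B$ is a \emph{head of shape $x$} if $B|a\cong B_{[x]}$. The shape is unique by Theorem~\ref{thm:blocks}(ii), and its level is the \emph{level} of $a$. For heads $a$ and $b$ we write $a\prec b$ if $a\le b$ and $a$ has smaller level than $b$.
\end{definition}

In particular $0$ is a head of shape $\emptyset$.

\begin{lemma}\label{lem:arrows}
Let $a\prec b$ be heads of shapes $x$ and $y$. There is a unique arrow $h_{a,b}\colon x\to y$ such that $B|(b-a)\cong B_{[h_{a,b}]}$. If $a\prec b\prec d$, then $h_{a,d}=h_{b,d}\circ h_{a,b}$.
\end{lemma}

\begin{proof}
We have $B_{[y]}\cong B_{[x]}\times B|(b-a)$ and $[x]\ne[y]$. By Theorem~\ref{thm:blocks}, $B|(b-a)\cong B_u$ for a unique $u\in S$, and $[x]+u=[y]$. Now apply \eqref{eq:div}. For the last assertion, $B|(d-a)\cong B|(b-a)\times B|(d-b)$ gives $[h_{a,d}]=[h_{a,b}]+[h_{b,d}]$.
\end{proof}

For $s\in S$, relativizing a Scott sentence of $B_s$ gives a formula $\theta_s(z)$ which holds of $a\in B$ exactly when $B|a\cong B_s$. Since $S$ is countable, the following condition is expressed by an $\Lw$-sentence.

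\begin{definition}\label{def:sigma}
The sentence $\sigma$ says that $B$ is a Boolean algebra and that, for all heads $a,a'$ and every $c\in B$, there is a head $b$ with $a\prec b$ and $a'\prec b$ such that $c\le b$ or $\neg c\le b$.
\end{definition}

Let $B$ be a countable model of $\sigma$. Its heads are directed by $\prec$, and their levels are unbounded. By Lemma~\ref{lem:arrows}, their shapes and the arrows $h_{a,b}$ form a direct system. We let $\bM(B)$ be its direct limit. Every symbol of $\mathcal L$ is interpreted in all shapes of large enough level, so $\bM(B)$ is a countably infinite $\mathcal L$-structure. Its isomorphism type depends only on that of $B$.

Each head $a$ of shape $x$ comes with an $\mathcal L_{|x|}$-embedding $e_a\colon x\to\bM(B)$, and
\[
e_b\circ h_{a,b}=e_a\qquad(a\prec b).
\]
Every finite subset of $\bM(B)$ is contained in the range of some $e_a$. Note also that $a\prec b$ implies $a<b$. Hence $B$ is infinite and no head is equal to $1$.

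Conversely, let $M$ be an $\mathcal L$-structure with universe $\N$. Let $x_n$ be the shape that $M$ induces on $n$, and let $\iota_n\colon x_n\to x_{n+1}$ be the inclusion. Define
\[
\bB(M)=\Big\{(c_n)\in\prod_{n\in\N}B_{[\iota_n]}:\ c_n=0\text{ for almost all }n,\text{ or }c_n=1\text{ for almost all }n\Big\}.
\]

\begin{proposition}\label{prop:range}
The algebra $\bB(M)$ is a model of $\sigma$, and $\bM(\bB(M))\cong M$.
\end{proposition}

\begin{proof}
Let $a_m\in\bB(M)$ be equal to $1$ in the first $m$ coordinates and to $0$ in the others. Since $[\iota_0]+\dots+[\iota_{m-1}]=[x_m]$, this is a head of shape $x_m$, and $h_{a_m,a_{m+1}}=\iota_m$. For every $c\in\bB(M)$, either $c$ or $\neg c$ lies below some $a_m$. Both assertions will follow once we know that every head lies below some $a_m$.

Suppose that a head $a$ of shape $x$ does not. Then $\neg a\le a_m$ for some $m$, so $B_{[\iota_k]}$ is a direct factor of $B_{[x]}$ for every $k\ge m$. Choose such a $k$ with $k\ge|x|$. By Theorem~\ref{thm:blocks}, $[x]=[\iota_k]+u$ for some $u\in S$. This is impossible, because the span of $\iota_k$ is $\{k\}$, whereas the span of $[x]$ is $\{0,\dots,|x|-1\}$.
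\end{proof}

\subsection{A Transfer of Strategies}\label{ss.transfer}

The next lemma has the role that Elliott's existence and uniqueness theorems have in \cite{DVVV}.

\begin{lemma}\label{lem:EU}
Let $B$ and $B'$ be countable models of $\sigma$.
\begin{enumerate}[label=(\roman*)]
\item Let $a\in B$ be a head of shape $x$, let $h\colon x\to y$ be an arrow, and let $e\colon y\to\bM(B)$ be an $\mathcal L_{|y|}$-embedding with $e\circ h=e_a$. Then there is a head $b\succ a$ of shape $y$ with $h_{a,b}=h$ and $e_b=e$.
\item Let $a\prec b$ in $B$ and $a'\prec b'$ in $B'$ be heads with $h_{a,b}=h_{a',b'}$. Then every isomorphism $B|a\to B'|a'$ extends to an isomorphism $B|b\to B'|b'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Choose a head $d\succ a$ of level greater than $|y|$ such that the range of $e_d$ contains the range of $e$. Then $g=e_d^{-1}\circ e$ is an arrow from $y$ to the shape of $d$. We have
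\[
e_d\circ g\circ h=e_a=e_d\circ h_{a,d},
\]
so $h_{a,d}=g\circ h$. Consequently $B|(d-a)\cong B_{[h]}\times B_{[g]}$, and there is $b$ with $a\le b\le d$ such that $B|(b-a)\cong B_{[h]}$ and $B|(d-b)\cong B_{[g]}$. As $[x]+[h]=[y]$, the element $b$ is a head of shape $y$. It satisfies $h_{a,b}=h$ and $h_{b,d}=g$, whence $e_b=e_d\circ g=e$.

(ii) The algebras $B|(b-a)$ and $B'|(b'-a')$ are both isomorphic to $B_{[h_{a,b}]}$.
\end{proof}

\begin{theorem}\label{thm:transfer}
Let $B$ and $B'$ be countable models of $\sigma$, and let $\alpha<\omega_1$. Then
\[
\bM(B)\equiv_{\omega\cdot\alpha}\bM(B')\ \Rightarrow\ B\equiv_\alpha B'.
\]
In particular, $\bM(B)\cong\bM(B')$ implies $B\cong B'$.
\end{theorem}

\begin{proof}
Fix a winning strategy for Player II in $\EFD_{\omega\cdot\alpha}(\bM(B),\bM(B'))$. We describe how Player II wins $\EFD_\alpha(B,B')$ by running an auxiliary match of the former game, in which this strategy is followed.

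For a head $a\in B$, let $B[a]$ be the subalgebra $\{c\in B:c\le a\text{ or }\neg c\le a\}$. No head is equal to $1$. So an isomorphism $\Psi\colon B|a\to B'|a'$, where $a'$ is a head of $B'$, extends uniquely to an isomorphism $\tilde\Psi\colon B[a]\to B'[a']$. When the clock of the main match shows $\beta$, Player II will have heads $a\in B$ and $a'\in B'$ of the same shape $x$, and an isomorphism $\Psi\colon B|a\to B'|a'$, such that
\begin{enumerate}[label=(\alph*)]
\item every pair played in the main match has the form $(c,\tilde\Psi(c))$ with $c\in B[a]$;
\item the clock of the auxiliary match shows $\omega\cdot\beta$, and the pairs played in it are the pairs $(e_a(i),e_{a'}(i))$ for $i<|x|$.
\end{enumerate}

\textbf{The start.} Take $a=0$, $a'=0$ and $x=\emptyset$.

\textbf{A round.} Suppose that Player I lowers the clock to $\beta'<\beta$ and plays $c\in B$. The case $c\in B'$ is symmetric. By $\sigma$, there is a head $b\succ a$ with $c\in B[b]$. Let $y$ be its shape, and put $h=h_{a,b}$ and $m=|y|-|x|$.

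In the auxiliary match, let Player I play the $m$ elements $e_b(j)$ for which $j$ is outside the range of $h$, with the clock values
\[
\omega\cdot\beta'+m-1,\ \dots,\ \omega\cdot\beta'+1,\ \omega\cdot\beta'.
\]
These moves are legal, since $\omega\cdot\beta'+m<\omega\cdot\beta$. Let $e(j)\in\bM(B')$ be the answer to $e_b(j)$, and put $e(h(i))=e_{a'}(i)$ for $i<|x|$. Because $e_b\circ h=e_a$, the pairs played in the auxiliary match are now the pairs $(e_b(j),e(j))$ for $j<|y|$. They form a partial isomorphism. Hence $e$ is an $\mathcal L_{|y|}$-embedding of $y$, and $e\circ h=e_{a'}$.

Lemma~\ref{lem:EU}(i) gives a head $b'\succ a'$ of shape $y$ with $h_{a',b'}=h$ and $e_{b'}=e$. By Lemma~\ref{lem:EU}(ii), $\Psi$ extends to an isomorphism $\Psi'\colon B|b\to B'|b'$, and then $\tilde\Psi'$ extends $\tilde\Psi$. Player II answers with $\tilde\Psi'(c)$. Conditions (a) and (b) hold for $b$, $b'$, $\Psi'$ and $\beta'$.

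When the clock reaches $0$, Player II wins by (a). The last assertion of the theorem follows from Theorem~\ref{thm:KS}(iii).
\end{proof}

\section{From Boolean Algebras to Structures}\label{s.back}

It remains to express properties of $\bM(B)$ in the language of $B$. Put
\[
\gamma=\Big(\sup_{s\in S}\qr(\theta_s)\Big)+1.
\]
This ordinal is countable because $S$ is.

\begin{proposition}\label{prop:translate}
For every $\Lw$-sentence $\phi$ in the language $\mathcal L$ there is an $\Lw$-sentence $\phi^\circ$ in the language of Boolean algebras, of rank at most $\gamma+\qr(\phi)$, such that for every countable model $B$ of $\sigma$,
\[
\bM(B)\models\phi\iff B\models\phi^\circ .
\]
In particular, $B\equiv_{\gamma+\alpha}B'$ implies $\bM(B)\equiv_\alpha\bM(B')$ for countable models of $\sigma$.
\end{proposition}

\begin{proof}
Let $\phi(\bar v)$ be a formula, $x$ a shape, and $\bar\imath$ a tuple from $x$ of the same length as $\bar v$. By induction on $\phi$ we define a formula $\phi^{x,\bar\imath}(z)$, of rank at most $\gamma+\qr(\phi)$, such that for every head $a\in B$ of shape $x$,
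\[
B\models\phi^{x,\bar\imath}(a)\iff\bM(B)\models\phi(e_a(\bar\imath)).
\]
For an arrow $h\colon x\to y$, let $\chi_h(z,w)$ be the formula $z\le w\wedge\theta_{[h]}(w-z)$. If $a$ is a head of shape $x$, then $\chi_h(a,b)$ holds exactly when $b$ is a head, $a\prec b$ and $h_{a,b}=h$.

If $\phi$ is atomic, let $\phi^{x,\bar\imath}(z)$ be $\exists w\bigvee_h\chi_h(z,w)$. The disjunction is over the arrows $h\colon x\to y$ such that $\phi$ is an $\mathcal L_{|y|}$-formula and $y\models\phi(h(\bar\imath))$. This formula has rank at most $\gamma$. It has the required meaning because $a$ lies below heads of arbitrarily high level.

The translation commutes with negations and with countable conjunctions and disjunctions. If $\phi$ is $\exists v\,\psi(\bar v,v)$, let $\phi^{x,\bar\imath}(z)$ be
\[
\exists w\bigvee_{h\colon x\to y}\ \bigvee_{j<|y|}\Big(\chi_h(z,w)\wedge\psi^{y,(h(\bar\imath),j)}(w)\Big).
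\]
This is correct because every element of $\bM(B)$ has the form $e_b(j)$ for some head $b\succ a$. Its rank is at most $\gamma+\qr(\psi)+1$.

For a sentence $\phi$, take $\phi^\circ=\phi^{\emptyset,\emptyset}(0)$.
\end{proof}

\begin{theorem}\label{thm:main}
The maps $M\mapsto\bB(M)$ and $B\mapsto\bM(B)$ can be realized as Borel maps between the space of $\mathcal L$-structures with universe $\N$ and $\Mod(\sigma)$. They induce mutually inverse bijections on isomorphism types. For every sentence $\phi$ in the language $\mathcal L$, the models of $\phi$ correspond to the models of $\sigma\wedge\phi^\circ$. Consequently, countable Boolean algebras are faithfully Borel complete.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:range} we have $\bM(\bB(M))\cong M$. By Theorem~\ref{thm:transfer}, two countable models of $\sigma$ are isomorphic if and only if their invariants are. It follows that $M\cong N$ if and only if $\bB(M)\cong\bB(N)$, and that $\bB(\bM(B))\cong B$ for every countable model $B$ of $\sigma$. The statement about $\phi$ now follows from Proposition~\ref{prop:translate}.

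To see that $\bB$ is Borel, give every non-trivial $B_s$ the universe $\N$, with the same two numbers as its least and greatest elements. The universe of $\bB(M)$ is then a fixed countably infinite set, and the operations depend continuously on $M$.

For $\bM$, let $B\in\Mod(\sigma)$. Let $a_0$ be the zero of $B$. Let $a_{k+1}$ be the first element of $\N$ that is a head with $a_k\prec a_{k+1}$ and, if the number $k$ is a head of $B$, with $k\prec a_{k+1}$. This chain of heads is cofinal. The chain, its shapes and its arrows depend on $B$ in a Borel way, since they are defined by the formulas $\theta_s$. Listing the new elements of each successive shape in order gives a copy of $\bM(B)$ with universe $\N$.

Finally, let $Z$ be an invariant Borel set of $\mathcal L$-structures. Then $Z=\Mod(\phi)$ for some $\phi$, and the closure of $\bB(Z)$ under isomorphism is the Borel set $\Mod(\sigma\wedge\phi^\circ)$. So the restriction of $\bB$ to any invariant Borel set is a faithful reduction.
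\end{proof}

\begin{corollary}\label{cor:vaught}
Vaught's conjecture holds for all $\Lw$-sentences if and only if it holds for those whose models are Boolean algebras.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:main}, $\Mod(\phi)$ and $\Mod(\sigma\wedge\phi^\circ)$ have the same number of isomorphism types, and each is Borel reducible to the other. A Borel reduction maps a perfect set of pairwise non-isomorphic structures onto an uncountable analytic set of such structures, and that set again contains a perfect set. Hence $\phi$ is a counterexample to the conjecture if and only if $\sigma\wedge\phi^\circ$ is.
\end{proof}

For the last corollary we use a theorem of Harrison-Trainor \cite{HT}: there are satisfiable infinitary $\Pi_2$ sentences all of whose countable models have Scott rank above any prescribed countable ordinal. Such sentences have quantifier rank at most $\omega\cdot2$. We may regard them all as sentences of a single relational language $\mathcal L$ with infinitely many symbols of each arity, by adding the requirement that the unused relations are empty. Thus for every $\eta<\omega_1$ there is a satisfiable sentence in the language $\mathcal L$, of rank at most $\omega\cdot2$, whose countable models are infinite and have no Scott sentence of rank at most $\eta$.

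\begin{corollary}\label{cor:gaps}
There is $\delta<\omega_1$ such that, for every $\beta<\omega_1$, there is a satisfiable sentence of rank at most $\delta$ whose countable models are Boolean algebras, none of which has a Scott sentence of rank at most $\beta$.
\end{corollary}

\begin{proof}
Apply the construction to the language $\mathcal L$ just described, and put $\delta=\max\{\qr(\sigma),\gamma+\omega\cdot2\}$. We may assume that $\beta\ge1$. Choose $\phi$ as above for $\eta=\omega\cdot\beta$. The sentence $\sigma\wedge\phi^\circ$ has rank at most $\delta$, and it is satisfiable by Theorem~\ref{thm:main}.

Let $B$ be one of its countable models. Then $\bM(B)\models\phi$. By Theorem~\ref{thm:KS}(ii) there is a countable $N$ with $N\equiv_{\omega\cdot\beta}\bM(B)$ and $N\not\cong\bM(B)$. This $N$ is infinite, since $\omega\cdot\beta\ge\omega$. Theorem~\ref{thm:transfer} gives $\bB(N)\equiv_\beta B$, while $\bB(N)\not\cong B$ by Theorem~\ref{thm:main}. So $B$ has no Scott sentence of rank at most $\beta$.
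\end{proof}

\end{document}
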